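\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{mydef}{Definition}
\newtheorem{ass}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\A}{\mathbb A}
\newcommand{\KK}{\mathbf K}
\newcommand{\D}{\mathrm D}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{Interior regularity of the stress in perfect plasticity\\
with Tresca's and other isotropic yield criteria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
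\maketitle

\begin{abstract}
We show that the stress in perfect plasticity belongs to $W^{1,2}_{loc}$ for every isotropic, pressure-insensitive convex yield criterion, in particular for Tresca's. No smoothness or curvature of the yield surface is needed. The result holds in all dimensions, for the static, quasi-static and dynamic models, and also for bounded isotropic yield sets that depend on the pressure. For anisotropic sets we prove a fractional estimate, and we show by examples that its exponents are optimal. In particular, isotropy cannot be dropped.
\end{abstract}

\section{Introduction}
We study interior differentiability of the stress $\sigma$ in the Prandtl--Reuss system
\begin{equation}\label{PR}
\varrho\,\dot v-\divv\sigma=f,\qquad \D v=\A\dot\sigma+q,\qquad \sigma\in\KK,\qquad q\in N_{\KK}(\sigma), \tag{PR}
\end{equation}
and in its static counterpart, the Hencky system
\begin{equation}\label{H}
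-\divv\sigma=f,\qquad \D v=\A\sigma+q,\qquad \sigma\in\KK,\qquad q\in N_{\KK}(\sigma). \tag{H}
\end{equation}
Here $\D v$ is the symmetric part of $\nabla v$, $\A$ is the elastic compliance, $\KK$ is the convex yield set and $N_\KK$ is its normal cone. In \eqref{PR}, $v$ is the velocity and $q$ is the plastic strain rate. The problem is quasi-static for $\varrho=0$ and dynamic for $\varrho>0$. In \eqref{H}, $v$ is the displacement and $q$ is the plastic strain. In both systems $q$ is in general only a measure.

The two classical yield sets are those of von Mises and of Tresca,
\[
\KK_{M}=\{\sigma:\ |\sigma^D|\le \sqrt2\,k\},\qquad
\KK_{T}=\{\sigma:\ \lambda_{\max}(\sigma)-\lambda_{\min}(\sigma)\le 2k\},
\]
where $\sigma^D$ is the trace-free part of $\sigma$. For the first one it has long been known that $\sigma\in W^{1,2}_{loc}$. We prove the same for the second one. The only properties of $\KK_T$ that we use are convexity, boundedness of its deviatoric section and invariance under rotations.

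\subsection*{Motivation and known results}
In the static and quasi-static problems the field $v$ may jump and need not be unique. The stress is unique, and its Sobolev regularity is the basic regularity result of the theory. It is also what gives a pointwise meaning to the flow rule $q\in N_\KK(\sigma)$ on slip surfaces, see \cite{FGM,BM18}.

For the von Mises set, $\sigma\in W^{1,2}_{loc}$ was proved for \eqref{H} by Seregin \cite{Ser}, see also \cite{BF93,FS}. The quasi-static case is due to Bensoussan and Frehse \cite{BF96} and to Demyanov \cite{Dem}. Babadjian and Mora \cite{BM18} treated the planar Drucker--Prager cone. For the dynamic problem, Mifsud \cite{Mif} allows any convex set, but his result is a short-time one.

The closest work that we know is by Babadjian, Giacomini and Mora \cite{BGM}. They prove $W^{1,2}_{loc}$ regularity for the quasi-static and dynamic problems when the deviatoric section of $\KK$ has a $C^2$ boundary with positive definite second fundamental form. Tresca's set violates both conditions in dimension $d\ge3$, since its boundary has edges and contains segments. To our knowledge this case has been open for all three models.

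The obstacle is localization. A cutoff function produces an error term of size $|q||\nabla\sigma|$, and the known proofs absorb it by the term $|q||\nabla\sigma|^2$ that comes from curvature. We show that the error sees only the rotation of the principal axes of $\sigma$. In these directions an isotropic yield surface is always curved enough.

To use this for solutions whose strain is a measure, we start from an idea of Burczak and Kaplick\'y \cite{BK}, who built on work of Diening and Ettwein \cite{DE}. They proved a second-order Caccioppoli estimate for the evolutionary symmetric $\varphi$-Laplacian directly for local weak solutions, by averaging the inequality for differences over the length of the shift. Errors that involve shorter shifts are then dominated by the averaged main term, with the same cutoff function. We average over the direction of the shift as well, which makes the equilibrium equation available, and we combine each shift with a small rotation of the stress. No approximation of the system is needed.

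\subsection*{Outline of the paper}
Section \ref{s:pre} fixes the assumptions and the notion of solution. The results are stated in Section \ref{s:main}. Section \ref{s:aux} contains the calculus of averaged differences, and Section \ref{s:proofs} the proofs. Section \ref{s:rem} comments on their scope. The Appendix collects facts on yield sets and lists examples.

\section{Preliminaries}\label{s:pre}
Let $\Omega\subset\R^d$, $d\ge2$, be open and bounded, and let $I=(0,t_*)$ be a bounded interval. By $\Sym$ and $\Sym_0$ we denote the symmetric and the trace-free symmetric $d\times d$ matrices. Matrices carry the Frobenius norm, and $[W,S]=WS-SW$. Repeated indices are summed. The norms of $L^s(\Omega)$ and $W^{1,s}(\Omega)$ are $\|\cdot\|_s$ and $\|\cdot\|_{1,s}$, and $s'=s/(s-1)$. Differences are written as
\[
\delta_hg(x)=g(x+h)-g(x).
\]

\subsection*{Yield sets}
\begin{ass}\label{a:K}
The density $\varrho\ge0$ is constant, and $\A:\Sym\to\Sym$ is constant, linear, symmetric and positive definite. The space $\V$ is either $\Sym_0$ or $\Sym$, and $\Pi$ is the orthogonal projection of $\Sym$ onto $\V$. The yield set is
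\[
\KK=\{\sigma\in\Sym:\ \Pi\sigma\in K\},
\]
where $K\subset\V$ is nonempty, compact and convex.
\end{ass}
The choice $\V=\Sym_0$ gives the pressure-insensitive criteria, such as $\KK_M$ and $\KK_T$. We put
\[
R=\max_{\tau\in K}|\tau|,\qquad H(n)=\max_{\tau\in K}\tau:n\quad(n\in\V).
\]
The function $H$ is positively $1$-homogeneous and $R$-Lipschitz. We call $K$ \emph{isotropic} if $QKQ^T=K$ for all $Q\in SO(d)$. The tensor $\A$ is never required to be isotropic.

\begin{mydef}\label{d:om}
The modulus of anisotropy of $K$ is
\[
\omega(r)=\sup\big|H(e^{W}ne^{-W})+H(e^{-W}ne^{W})-2H(n)\big|,
\]
where the supremum is over $n\in\V$ with $|n|=1$ and skew-symmetric $W$ with $|W|\le r$.
\end{mydef}
For isotropic $K$ we have $\omega\equiv0$. Other properties of $\omega$ are given in Lemma \ref{l:om} in the Appendix.

\subsection*{Notion of a local weak solution}
Throughout, $s=2$ for the dynamic problem and $s=d$ for the other two.

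\begin{mydef}\label{d:flow}
A triple $(\sigma,v,e)$ is admissible if
\[
\sigma\in L^s(\Omega;\Sym),\quad \divv\sigma\in L^s(\Omega;\R^d),\quad
v\in L^{s'}(\Omega;\R^d),\quad e\in L^2(\Omega;\Sym),
\]
$\Pi\sigma\in K$ a.e., and $q:=\D v-e$ is a finite $\V$-valued measure on $\Omega$. We write $q=n_q|q|$ for its polar decomposition. The triple obeys the flow rule if, in addition,
\begin{equation}\label{flow}
\int_\Omega\zeta\,H(n_q)\,d|q|=-\int_\Omega\big(\zeta\,\sigma:e+\divv(\zeta\sigma)\cdot v\big)\,dx
\qquad\text{for all }\zeta\in C_c^\infty(\Omega).
\end{equation}
\end{mydef}
The right-hand side of \eqref{flow} is the Kohn--Temam definition \cite{KT} of $\int\zeta\,\sigma:dq$. Thus \eqref{flow} is the usual weak form of $H(q)=\sigma:q$, that is, of $q\in N_\KK(\sigma)$.

\begin{mydef}\label{d:sol}
A pair $(\sigma,v)$ is a local weak solution of \eqref{H} if $-\divv\sigma=f$ and $(\sigma,v,\A\sigma)$ obeys the flow rule.

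A pair $(\sigma,v)$ is a local weak solution of \eqref{PR} if
\[
\sigma\in W^{1,1}(I;L^2)\cap L^\infty(I;L^s),\qquad v\in L^1(I;L^{s'}),\qquad \varrho v\in W^{1,1}(I;L^2),
\]
if at almost every time $\varrho\dot v-\divv\sigma=f$ and $(\sigma,v,\A\dot\sigma)$ obeys the flow rule, and if $\int_I|q(t)|(\Omega)\,dt<\infty$.
\end{mydef}

\subsection*{Solutions of boundary value problems}
Definition \ref{d:sol} contains no boundary conditions, and it is preserved under restriction to subdomains. It is satisfied by the solutions of the standard existence theory, which assumes that $0$ is an interior point of $K$ and, where needed, a safe load condition. See \cite{KT,Tem} for \eqref{H}, \cite{Suq,DDM} for the quasi-static problem and \cite{AL,BM15} for the dynamic one. None of these existence results is used in our proofs.

\section{Main results}\label{s:main}
\begin{ass}\label{a:data}
The data satisfy the following conditions.
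\begin{itemize}
\item For \eqref{H}: $f\in W^{1,d}(\Omega)$ and $\Delta f\in L^d(\Omega)$.
\item For \eqref{PR} with $\varrho=0$: $f\in L^\infty(I;W^{1,d})$, $\Delta f\in L^\infty(I;L^d)$ and $\sigma(0)\in W^{1,2}(\Omega)$.
\item For \eqref{PR} with $\varrho>0$: $f\in L^1(I;W^{1,2})$ and $\sigma(0),v(0)\in W^{1,2}(\Omega)$.
\end{itemize}
\end{ass}
If these conditions hold only locally, one applies the results on a subdomain.

Put $\|g\|_*=\|g(0)\|_{1,2}+\int_I\|\dot g\|_2\,dt$ and $\Theta=(\|\sigma\|_d+\|f\|_{1,d}+\|\Delta f\|_d)\|v\|_{d'}$. The estimates involve two finite quantities:
\[
\begin{array}{lll}
\EE=\|\sigma\|_2^2+\Theta, & \PP=|q|(\Omega) & \text{for \eqref{H}},\\[3pt]
\EE=\|\sigma\|_*^2+\int_I\Theta\,dt, & \PP=\int_I|q|(\Omega)\,dt & \text{for \eqref{PR} with }\varrho=0,\\[3pt]
\EE=\|\sigma\|_*^2+\|v\|_*^2+\|f\|^2_{L^1(I;W^{1,2})},\quad & \PP=\int_I|q|(\Omega)\,dt\quad & \text{for \eqref{PR} with }\varrho>0.
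\end{array}
\]
Fix an open set $\Omega'\Subset\Omega$ and put $r_0=\min\{1,\frac14\dist(\Omega',\partial\Omega)\}$. The letter $C$ denotes constants that depend only on $d,\A,\varrho,t_*,\Omega',\Omega$. In particular, they do not depend on $K$. For \eqref{H}, the supremum in time and the terms containing $\varrho$ are to be omitted below.

\subsection*{Result for isotropic yield sets}
\begin{theo}\label{t:iso}
Let Assumptions \ref{a:K} and \ref{a:data} hold and let $K$ be isotropic. Then every local weak solution of \eqref{H} or \eqref{PR} satisfies
\begin{equation}\label{e:iso}
\sup_{t\in[0,t_*]}\int_{\Omega'}\big(|\nabla\sigma|^2+\varrho|\nabla v|^2\big)(t)\le C\,(\EE+R\,\PP).
\end{equation}
Hence $\sigma\in W^{1,2}_{loc}(\Omega)$ for \eqref{H} and $\sigma\in L^\infty(I;W^{1,2}_{loc}(\Omega))$ for \eqref{PR}. If $\varrho>0$, then also $v\in L^\infty(I;W^{1,2}_{loc}(\Omega))$. In particular, this holds for Tresca's criterion in every dimension.
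\end{theo}

\begin{cor}\label{c:flow}
Under the assumptions of Theorem \ref{t:iso}, and at almost every time in the case of \eqref{PR}, $|q|$-almost every point is a Lebesgue point of $\sigma$. The Lebesgue value $\tilde\sigma$ satisfies $n_q\in N_\KK(\tilde\sigma)$ $|q|$-almost everywhere.
\end{cor}

\subsection*{Results for general yield sets}
Theorem \ref{t:iso} is the case $\omega\equiv0$ of the next estimate.

\begin{theo}\label{t:gen}
Let Assumptions \ref{a:K} and \ref{a:data} hold. Then every local weak solution of \eqref{H} or \eqref{PR} satisfies, for $|h|<r_0$,
\begin{equation}\label{e:gen}
\sup_{t\in[0,t_*]}\int_{\Omega'}\big(|\delta_h\sigma|^2+\varrho|\delta_hv|^2\big)(t)
\le C\,(\EE+R\,\PP)\,|h|^2+C\,\PP\,\omega(|h|).
\end{equation}
The right-hand side is $O(|h|)$ for every $K$. It is $O(|h|^{m'})$ if $K$ is $m$-convex for some $m\in[2,\infty)$, in the sense that for some $\kappa>0$
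\begin{equation}\label{mconv}
(\tau-\tau'):n\ge\kappa|\tau-\tau'|^m
\quad\text{whenever }\tau,\tau'\in K,\ n\in\V,\ |n|=1,\ \tau:n=H(n).
\end{equation}
\end{theo}
The case $m=2$ gives $W^{1,2}_{loc}$ regularity. It includes the yield sets of \cite{BGM}, and it also allows corners.

To show that the exponents are optimal, let $d=3$ and $\V=\Sym_0$. Complete the matrices
\[
E_i=2^{-1/2}(e_i\otimes e_3+e_3\otimes e_i),\qquad i=1,2,
\]
to an orthonormal basis $E_1,\dots,E_5$ of $\Sym_0$. Let $K_m$ be the unit ball of the $\ell^m$ norm in this basis. Its modulus satisfies $\omega(r)=O(r^{m'})$, see Subsection \ref{s:ex}.

\begin{theo}\label{t:sharp}
Let $\Omega=(-1,1)^3$, $I=(0,1)$, $f=0$, and let $\A$ be the identity.
\begin{enumerate}
\item[(i)] Let $K=K_\infty$. Each of the problems \eqref{H}, \eqref{PR} with $\varrho=0$ and \eqref{PR} with $\varrho=\frac12$ has a local weak solution whose stress jumps across the plane $x_1=0$. For \eqref{PR} the initial data are constant, and the jump is present at all positive times.
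\item[(ii)] Let $K=K_m$ with $2<m<\infty$. Then \eqref{H} has a local weak solution such that $\sigma\notin W^{\gamma,2}_{loc}(\Omega)$ for every $\gamma>m'/2$.
\end{enumerate}
\end{theo}
Taking $m=4$, we see that without isotropy $W^{1,2}_{loc}$ regularity can fail even for a strictly convex $K$ with real-analytic boundary.

\section{Auxiliary results}\label{s:aux}
We begin with integration by parts against the measure $q$. A subscript $\varepsilon$ denotes standard mollification.

\begin{lem}\label{l:ibp}
Let $(\sigma,v,e)$ be admissible. Let $T\in L^2(\Omega;\Sym)$ have compact support, with $\divv T\in L^s$ and $\Pi T$ continuous. Then
\begin{equation}\label{ibp}
\int\Pi T:dq=-\int\big(T:e+\divv T\cdot v\big)\,dx.
\end{equation}
Moreover, the right-hand side of \eqref{flow} equals $\lim_{\varepsilon\to0}\int\zeta\,\Pi\sigma_\varepsilon:dq$.
\end{lem}
\begin{proof}
For $T_\varepsilon$, formula \eqref{ibp} is the definition of $\D v$, because $q$ takes values in $\V$. As $\varepsilon\to0$, we have $\Pi T_\varepsilon\to\Pi T$ uniformly, $T_\varepsilon\to T$ in $L^2$ and $\divv T_\varepsilon\to\divv T$ in $L^s$. This proves \eqref{ibp}. For the last claim take $T=\zeta\sigma_\varepsilon$ and let $\varepsilon\to0$ on the right-hand side.
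\end{proof}

Next we introduce the averages. Let $0<r<r_0$ and let $\mathbb S$ be the unit sphere of $\R^d$. For $0<|h|<r$ put
\[
\phi(h)=\frac{|h|^{1-d}}{r|\mathbb S|},\qquad
a(h)=\Big(1-\frac{|h|}r\Big)\frac h{|h|},\qquad
G(h)=\frac1{r^2|\mathbb S|}\int_{|h|}^r\Big(1-\frac lr\Big)l^{1-d}\,dl,
\]
and extend these functions by zero. Then $\phi$ is an even probability density, $a$ is odd and $|a|\le1$. We write
\[
Mg(x)=\int\phi(h)\,g(x+h)\,dh=\fint_0^r\!\fint_{\mathbb S}g(x+l\theta)\,d\theta\,dl,
\qquad \bar g=G*g.
\]

\begin{lem}\label{l:ker}
We have $G\ge0$ and $\int G\le1$. For $g\in L^1_{loc}(\R^d)$,
\begin{gather}
\partial_k\bar g(x)=\frac1r\int\phi(h)\,a_k(h)\,g(x+h)\,dh=\frac1r\int\phi(h)\,a_k(h)\,\delta_hg(x)\,dh,\label{grad}\\
\Delta\bar g=r^{-2}(Mg-g).\label{lap}
\end{gather}
\end{lem}
\begin{proof}
The function $G$ belongs to $W^{1,1}(\R^d)$, and $\nabla G=-r^{-1}\phi\,a$. Since $\phi\,a$ is odd, this gives \eqref{grad}. It also gives $\int G=-\frac1d\int h\cdot\nabla G=\frac1{6d}$. By density it suffices to prove \eqref{lap} for smooth $g$. Applying \eqref{grad} to $\partial_kg$, we get
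\[
\Delta\bar g(x)=\frac1{r^2}\fint_{\mathbb S}\int_0^r\Big(1-\frac lr\Big)\frac{d}{dl}g(x+l\theta)\,dl\,d\theta=\frac{Mg(x)-g(x)}{r^2}.\qedhere
\]
\end{proof}
This lemma is where the idea of \cite{BK} enters. Because the length of the shift is uniformly distributed, the kernel $\phi\,a$ in \eqref{grad} is dominated by the kernel $\phi$ in \eqref{lap}. This is the many-dimensional form of the averaging inequality in Step 3 of the proof of Theorem 1 there. It would fail for a bounded kernel $\phi$.

Fix $\eta\in C_c^\infty(\Omega;[0,1])$ that equals $1$ on the $r_0$-neighbourhood of $\Omega'$ and is supported in its $2r_0$-neighbourhood. From now on
\[
\zeta=\eta^2,\qquad \zeta_j=\partial_j\zeta,\qquad \zeta_{jk}=\partial_j\partial_k\zeta.
\]
Functions on $\Omega$ are extended by zero. Near the support of $\eta$, the operation $g\mapsto\bar g$ commutes with derivatives taken in $\Omega$. Define
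\[
\langle g,k\rangle_r=\frac1{2r^2}\iint\zeta(x)\,\phi(h)\,\delta_hg(x)\cdot\delta_hk(x)\,dh\,dx,
\qquad [g]_r=\langle g,g\rangle_r^{1/2}.
\]
For fixed $r$ this is a bounded, symmetric, nonnegative bilinear form on $L^2(\Omega)$.

\begin{lem}\label{l:form}
For $g,k\in L^2(\Omega)$ we have, with $C$ independent of $r$,
\begin{gather}
\Big|\langle g,k\rangle_r+\int\zeta\,\Delta\bar g\cdot k\Big|
+\Big|\langle g,k\rangle_r+\int\zeta\,\Delta\bar k\cdot g\Big|
\le C\big([g]_r+\|g\|_2\big)\|k\|_2,\label{f1}\\
\|\eta\nabla\bar g\|_2+\big\|\nabla\overline{\zeta_jg}\big\|_2\le C\big([g]_r+\|g\|_2\big),\label{f2}\\
\int_{\Omega'}|\delta_{z}g|^2\le C r^2[g]_r^2\qquad\text{for }|z|\le r.\label{f3}
\end{gather}
If $g\in W^{1,2}(\Omega)$, then $[g]_r\le\|\nabla g\|_2$.
\end{lem}
\begin{proof}
The substitution $(x,h)\mapsto(x+h,-h)$ preserves $\phi(h)\,dh\,dx$ and changes the sign of $\delta_hg(x)$. We apply it to the part of $\langle g,k\rangle_r$ that contains $k(x+h)$. With \eqref{lap} this gives
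\[
\langle g,k\rangle_r=-\frac1{2r^2}\iint\phi\,\big(\zeta(x)+\zeta(x+h)\big)\,\delta_hg\cdot k
=-\int\zeta\,\Delta\bar g\cdot k-\frac J2,
\]
where $J=r^{-2}\iint\phi\,\delta_h\zeta\,\delta_hg\cdot k$. We have $|\delta_h\zeta(x)|\le Cr\,(\eta(x)+\eta(x+h))$. The Cauchy--Schwarz inequality and the same substitution therefore yield $|J|\le C[g]_r\|k\|_2$. Since $M$ is self-adjoint,
\[
\int\zeta\,\Delta\bar k\cdot g-\int\zeta\,\Delta\bar g\cdot k
=\frac1{r^2}\int k\cdot\big(M(\zeta g)-\zeta Mg\big)
=J+\int(\Delta\bar\zeta)\,g\cdot k.
\]
As $|\Delta\bar\zeta|\le\|\Delta\zeta\|_\infty$, we obtain \eqref{f1}.

Estimate \eqref{f2} follows from \eqref{grad}, Jensen's inequality and the bound
\[
|\delta_h(\zeta_jg)(x)|\le C\eta(x)|\delta_hg(x)|+Cr|g(x+h)|.
\]

For \eqref{f3}, write $\delta_zg(x)=\delta_hg(x)-\delta_{h-z}g(x+z)$. We square this identity, average over $h\in B_{r/2}(z/2)$ and integrate over $x\in\Omega'$. Both $h$ and $h-z$ lie in $B_r(0)$, where $\phi\ge r^{-d}/|\mathbb S|$, and $\zeta(x)=\zeta(x+z)=1$. This proves \eqref{f3}.

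The last claim follows from $\int\zeta|\delta_hg|^2\le|h|^2\|\nabla g\|_2^2$.
\end{proof}

The body force and the inertia will appear through the operator
\[
(\LL w)_i=(2\partial_jw_i-\partial_iw_j)\,\zeta_j+\zeta_i\divv w+w_i\,\Delta\zeta+w_j\,\zeta_{ij}
\]
and the bilinear form
\[
\FF_r(F,v)=-\int\big(\zeta\,\Delta\bar F+\LL\bar F\big)\cdot v.
\]

\begin{lem}\label{l:force}
Whenever the right-hand sides are finite,
\begin{gather}
|\FF_r(F,v)|\le C\big(\|F\|_{1,d}+\|\Delta F\|_d\big)\|v\|_{d'},\label{F1}\\
|\FF_r(F,v)-\langle F,v\rangle_r|\le C\|F\|_2\big([v]_r+\|v\|_2\big).\label{F2}
\end{gather}
\end{lem}
\begin{proof}
For \eqref{F1}, move the derivatives onto $F$ and use $\int G\le1$. For \eqref{F2}, the term with $\Delta\bar F$ is handled by \eqref{f1} with $g=v$ and $k=F$. The zero-order terms of $\LL$ contribute at most $C\|F\|_2\|v\|_2$. Each first-order term has the form
\[
\int\partial_l\bar F_k\,\zeta_jv_i=-\int F_k\,\partial_l\overline{\zeta_jv_i},
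\]
and it is bounded by means of \eqref{f2}.
\end{proof}

\section{Proofs of main results}\label{s:proofs}
The first subsection is formal. It explains the role of isotropy and is not used in the proofs that follow.

\subsection{Prologue. A priori estimates}
Take a smooth solution of \eqref{H} with $f=0$, and test the equilibrium equation with $\divv(\zeta\nabla v)$. As in \cite{Ser,BF93}, remove the full gradient by writing $\partial_kv_i=2(\D v)_{ik}-\partial_iv_k$. This leads to
\[
\int\zeta\,\A\partial_k\sigma:\partial_k\sigma+\int\zeta\,\partial_k\sigma:\partial_kq
=-2\int X\cdot\nabla\zeta+\text{controlled terms},\qquad X_j=q_{ik}\,\partial_k\sigma_{ij}.
\]
If $K$ is isotropic, then $\sigma$ and $q$ commute. At a given point choose a basis in which both are diagonal, with eigenvalues $\sigma_i$ and $q_i$, and suppose that the $\sigma_i$ are distinct. Since $\divv\sigma=0$, for each fixed $j$
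\[
X_j=\sum_iq_i\,\partial_i\sigma_{ij}=\sum_{i\ne j}(q_i-q_j)\,\partial_i\sigma_{ij}.
\]
So only off-diagonal entries are differentiated. Differentiating $\sigma q=q\sigma$ gives, for fixed $i\neq j$, the relation $(\sigma_i-\sigma_j)\nabla q_{ij}=(q_i-q_j)\nabla\sigma_{ij}$. By convexity, the diagonal entries contribute a nonnegative amount to $\partial_k\sigma:\partial_kq$. Hence
\[
\partial_k\sigma:\partial_kq\ge\sum_{i\ne j}\frac{q_i-q_j}{\sigma_i-\sigma_j}|\nabla\sigma_{ij}|^2
\ge\frac1{2R}\sum_{i\ne j}|q_i-q_j|\,|\nabla\sigma_{ij}|^2 .
\]
It follows that $|X|^2\le CR\,|q|\;\partial_k\sigma:\partial_kq$. The term with $X$ can thus be absorbed at the cost of $CR\int|q|$.

\subsection{Proof of Theorem \ref{t:gen}}
In Steps 1--3, $(\sigma,v,e)$ is any triple that obeys the flow rule, $F=-\divv\sigma$, and $0<r<r_0$. Near the support of $\zeta$ we have $\divv\bar\sigma=-\bar F$.

\subsubsection*{Step 1. A comparison stress}
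Define symmetric tensors $Z$, $U$ and $T$ by
\begin{align*}
Z_{ik}&=\big(\partial_k\bar\sigma_{ij}+\partial_i\bar\sigma_{kj}-\partial_j\bar\sigma_{ik}\big)\zeta_j+\bar F_i\zeta_k+\bar F_k\zeta_i,\\
U&=-\zeta\,\Delta\bar\sigma+Z-(\bar\sigma:\nabla^2\zeta)\,\Id,\\
T&=\zeta\sigma-r^2U.
\end{align*}
They have compact support, and they belong to $L^s\subset L^2$ by Lemma \ref{l:ker}. The expression $\partial_k\bar\sigma_{ij}-\partial_j\bar\sigma_{ik}$ is antisymmetric in $j$ and $k$, so its product with $\zeta_{jk}$ vanishes. Therefore, in the sense of distributions,
\begin{align*}
\partial_kZ_{ik}
&=\big(\Delta\bar\sigma_{ij}-\partial_i\bar F_j+\partial_j\bar F_i\big)\zeta_j
+\partial_i\bar\sigma_{kj}\,\zeta_{jk}+\partial_k\big(\bar F_i\zeta_k+\bar F_k\zeta_i\big)\\
&=\Delta\bar\sigma_{ij}\,\zeta_j+\partial_i\bar\sigma:\nabla^2\zeta+(\LL\bar F)_i .
\end{align*}
Also $\partial_k(\zeta\Delta\bar\sigma_{ik})=\Delta\bar\sigma_{ik}\,\zeta_k-\zeta\Delta\bar F_i$. Hence
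\begin{equation}\label{divU}
(\divv U)_i=\zeta\,\Delta\bar F_i+(\LL\bar F)_i-\bar\sigma:\partial_i\nabla^2\zeta .
\end{equation}
In particular, $\divv U$ and $\divv T$ belong to $L^s$.

Next we express $T$ as an average. Abbreviate $S=\sigma(x+h)$, $a=a(h)$, $b=\nabla\zeta(x)$ and
\[
W=a\otimes b-b\otimes a.
\]
By \eqref{grad} we have $r\,\partial_k\bar\sigma=\int\phi\,a_kS\,dh$, and thus $r\bar F=-\int\phi\,Sa\,dh$. Consequently,
\begin{align*}
rZ&=\int\phi\,\big(Sb\otimes a+a\otimes Sb-(a\cdot b)S-Sa\otimes b-b\otimes Sa\big)\,dh\\
&=\int\phi\,\big([W,S]-(a\cdot b)S\big)\,dh.
\end{align*}
Together with \eqref{lap}, this gives
\begin{equation}\label{T}
T=\int\phi\,\big((\zeta+r\,a\cdot b)\,S-r[W,S]\big)\,dh+r^2(\bar\sigma:\nabla^2\zeta)\,\Id .
\end{equation}
To first order, the integrand is a rotated and rescaled translate of $\sigma$.

\subsubsection*{Step 2. The comparison stress almost satisfies the yield condition}
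The projection $\Pi$ commutes with the map $S\mapsto[W,S]$. Hence $\Pi T$ is given by \eqref{T} with $\Pi S\in K$ in place of $S$ and $\Pi\,\Id$ in place of $\Id$. The integral is then a finite sum of smooth functions multiplied by convolutions of integrable kernels with the bounded function $\Pi\sigma$. It is therefore continuous. The last term vanishes if $\V=\Sym_0$. If $\V=\Sym$, then $|\sigma|\le R$, so this term is continuous and bounded by $CRr^2$. Thus $\Pi T$ is continuous, and the formula represents it at every point.

We claim that for all $x\in\Omega$ and all $n\in\V$ with $|n|=1$,
\begin{equation}\label{adm}
\Pi T(x):n-\zeta(x)H(n)\le C\big(Rr^2+\omega(r)\big).
\end{equation}
If $\eta(x)=0$, then $\zeta(x)=0$ and $b=0$. The integral in \eqref{T} vanishes and \eqref{adm} is clear. Let $\eta(x)>0$, and put
\[
\xi(h)=\frac r\zeta\big((a\cdot b)\,n+[W,n]\big)\in\V.
\]
This function is odd in $h$. Since $[W,S]:n=-S:[W,n]$ and $\Pi S\in K$ for a.e.\ $h$,
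\begin{align*}
\Pi T(x):n&\le\zeta\int\phi\;\Pi S:(n+\xi)\,dh+CRr^2\\
&\le\zeta\int\phi\,H(n+\xi)\,dh+CRr^2
=\frac\zeta2\int\phi\,\big(H(n+\xi)+H(n-\xi)\big)\,dh+CRr^2 .
\end{align*}
Let $L=4\|\nabla\eta\|_\infty$. Both $r|a\cdot b|/\zeta$ and $r|W|/\zeta$ are at most $Lr/\eta$. Parts (ii) and (i) of Lemma \ref{l:om} give
\[
\zeta\big(H(n+\xi)+H(n-\xi)-2H(n)\big)\le\eta^2\,\omega(Lr/\eta)+12RL^2r^2
\le(1+L)^2\omega(r)+12RL^2r^2 .
\]
This proves \eqref{adm}.

\subsubsection*{Step 3. The inequality at a fixed time}
By Steps 1 and 2, Lemma \ref{l:ibp} applies to $T$. Subtract \eqref{flow} from \eqref{ibp} and use $\zeta\sigma-T=r^2U$. With \eqref{adm} we obtain
\[
\int\big(U:e+\divv U\cdot v\big)\,dx=\frac1{r^2}\int\big(\Pi T:n_q-\zeta H(n_q)\big)\,d|q|
\le C\Lambda\,|q|(\Omega),
\]
where
\[
\Lambda=R+r^{-2}\omega(r).
\]
We estimate the left-hand side from below. Since $\bar F=-\divv\bar\sigma$, we have $|Z|\le C\eta|\nabla\bar\sigma|$. So \eqref{f1} and \eqref{f2} yield
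\[
\int U:e\ge\langle\sigma,e\rangle_r-C\big([\sigma]_r+\|\sigma\|_2\big)\|e\|_2 .
\]
By \eqref{divU},
\[
\int\divv U\cdot v\ge-\FF_r(F,v)-C\|\sigma\|_s\|v\|_{s'} .
\]
Altogether,
\begin{equation}\label{key}
\langle\sigma,e\rangle_r\le\FF_r(F,v)+C\big([\sigma]_r+\|\sigma\|_2\big)\|e\|_2
+C\|\sigma\|_s\|v\|_{s'}+C\Lambda\,|q|(\Omega).
\end{equation}

\subsubsection*{Step 4. Conclusion for the three models}
Put $y=\langle\sigma,\A\sigma\rangle_r+\varrho[v]_r^2$, where the second term is present only in the dynamic case. This quantity is finite, and $[\sigma]_r^2\le Cy$. We claim that
\begin{equation}\label{y}
\sup_t y\le C(\EE+\Lambda\PP).
\end{equation}

\emph{The Hencky problem.} Here $e=\A\sigma$ and $F=f$. By \eqref{key} and \eqref{F1},
\[
y\le C\EE^{1/2}y^{1/2}+C\EE+C\Lambda\PP,
\]
and Young's inequality gives \eqref{y}.

\emph{The quasi-static problem.} Here $e=\A\dot\sigma$ and $F=f$. The function $y$ is absolutely continuous, with $\dot y=2\langle\sigma,e\rangle_r$. By \eqref{key} and \eqref{F1}, at almost every time
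\[
\dot y\le C\|\dot\sigma\|_2\big(y^{1/2}+\|\sigma\|_2\big)+C\Theta+C\Lambda\,|q|(\Omega).
\]

\emph{The dynamic problem.} Here $e=\A\dot\sigma$ and $F=f-\varrho\dot v$. By \eqref{F2} and $[f]_r\le\|\nabla f\|_2$,
\[
\FF_r(F,v)\le-\varrho\langle\dot v,v\rangle_r+C\big(\|f\|_{1,2}+\|\dot v\|_2\big)\big([v]_r+\|v\|_2\big).
\]
Since $\dot y=2\langle\sigma,e\rangle_r+2\varrho\langle\dot v,v\rangle_r$, inequality \eqref{key} becomes
\[
\dot y\le C\big(\|\dot\sigma\|_2+\|\dot v\|_2+\|f\|_{1,2}\big)\big(y^{1/2}+\|\sigma\|_2+\|v\|_2\big)
+C\|\sigma\|_2\|v\|_2+C\Lambda\,|q|(\Omega).
\]

In both evolutionary cases $y(0)\le C\EE$, by the last claim of Lemma \ref{l:form}. We integrate in time and use $\sup_t\|g(t)\|_2\le\|g\|_*$. The finite number $Y=\max_{[0,t_*]}y$ then satisfies
\[
Y\le C\EE^{1/2}Y^{1/2}+C\EE+C\Lambda\PP,
\]
which again gives \eqref{y}.

Finally, take $r=|h|$. Then \eqref{y} and \eqref{f3} yield \eqref{e:gen}. The remaining statements of the theorem follow from parts (iii) and (iv) of Lemma \ref{l:om}. \qed

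\subsection{Proofs of Theorem \ref{t:iso} and Corollary \ref{c:flow}}
If $K$ is isotropic, then $H(QnQ^T)=H(n)$ for all $Q\in SO(d)$, so $\omega\equiv0$. Thus \eqref{e:gen} bounds the difference quotients in $L^2(\Omega')$, uniformly in $h$ and $t$. This proves \eqref{e:iso}.

The corollary follows by the argument of \cite{FGM,BM18}. Fix a time at which the flow rule holds. For a function in $W^{1,2}_{loc}$, $\HH^{d-1}$-almost every point is a Lebesgue point \cite[Sections 4.7 and 4.8]{EG}. If $\D v$ is a measure, it vanishes on $\HH^{d-1}$-null sets \cite{ACD}, and hence so does $q$. Therefore $\Pi\sigma_\varepsilon\to\Pi\tilde\sigma\in K$ boundedly and $|q|$-almost everywhere. By Lemma \ref{l:ibp} and \eqref{flow}, used with arbitrary test functions, $\Pi\tilde\sigma:n_q=H(n_q)$ holds $|q|$-almost everywhere. This means that $n_q\in N_\KK(\tilde\sigma)$. \qed

\subsection{Proof of Theorem \ref{t:sharp}}
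All examples are antiplane shears,
\[
v=\sqrt2\,w\,e_3,\qquad \sigma=\sigma_1E_1+\sigma_2E_2,
\]
with $w,\sigma_1,\sigma_2$ independent of $x_3$. For such fields
\[
\D v=\partial_1w\,E_1+\partial_2w\,E_2,\qquad
\divv\sigma=2^{-1/2}(\partial_1\sigma_1+\partial_2\sigma_2)\,e_3 .
\]
The function $H$ is the $\ell^{m'}$ norm in the basis $E_1,\dots,E_5$.

\subsubsection*{Part (i)}
Let $\psi:\R\to[0,1]$ be smooth, zero on $(-\infty,1]$ and positive on $(1,\infty)$. Put $\sigma_1=1$ and choose $\sigma_2$, $w$ and a function $\mu$ as follows:
\[
\begin{array}{l|lll}
 & \sigma_2 & w & \mu\\ \hline
\text{\eqref{H}} & \sgn x_1 & x_1+(1+x_2)\sgn x_1 & 2(1+x_2)\\
\text{\eqref{PR}},\ \varrho=0 & t\sgn x_1 & (1+x_2)\sgn x_1 & 2(1+x_2)\\
\text{\eqref{PR}},\ \varrho=\frac12 & \psi(x_2+t)\sgn x_1 & \psi(x_2+t)\sgn x_1 & 2\psi(x_2+t)
\end{array}
\]
In each case $\sigma\in K_\infty$, the balance of momentum holds, and $q$ equals $\mu E_1$ times the area measure on $\{x_1=0\}$. We have $\mu\ge0$ and $\sigma_\varepsilon:E_1=1=H(E_1)$. So the flow rule holds by Lemma \ref{l:ibp}. For \eqref{PR} the initial stress is $E_1$, and in the dynamic case the initial velocity is $0$.

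\subsubsection*{Part (ii)}
We make the stress constant along a family of straight lines. For the circular yield set this structure is studied in \cite{BaF}. Let $\beta=m'-1\in(0,1)$. For $c\ge0$ put
\[
P(c)=(1+c^{m'})^{-1/m}\,(1,-c^\beta).
\]
Then $|P(c)|_{\ell^m}=1$ and $P(c)\cdot(1,-c)=|(1,-c)|_{\ell^{m'}}$. Hence $P(c)$ maximizes $\tau\mapsto\tau\cdot(1,-c)$ on the unit ball of $\ell^m$, and so
\begin{equation}\label{tang}
P'(c)\cdot(1,-c)=0\qquad\text{for }c>0.
\end{equation}

Let $N_j=\lfloor2^{j\beta}j^{-2}\rfloor$, and choose $j_0$ with $\sum_{j\ge j_0}N_j2^{-j}<\frac12$. Place in $(0,\frac12)$ pairwise disjoint intervals, $N_j$ of them of length $2^{-j}$ for each $j\ge j_0$. Let $c:\R\to[0,1]$ be the tent function with slopes $\pm\frac12$ over each of these intervals, and zero elsewhere. The variation of $P\circ c$ over an interval of length $2^{-j}$ from this family is $O(2^{-j\beta})$. Since $\sum_jN_j2^{-j\beta}<\infty$, the function $P\circ c$ is absolutely continuous.

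On the strip $|x_2|<1$, the equation $x_1=z+c(z)\,x_2$ defines a bi-Lipschitz change of variables $(x_1,x_2)\leftrightarrow(z,x_2)$, with
\[
\nabla z=\frac{(1,-c(z))}{1+c'(z)\,x_2}.
\]
Put $B(z)=P(c(z))\cdot(c(z),1)$, which is absolutely continuous, and define
\[
(\sigma_1,\sigma_2)=P(c(z)),\qquad w=x_2B(z)+\int_0^z\big(|B'|+2\big).
\]
These functions are continuous and belong to $W^{1,1}(\Omega)$. By \eqref{tang}, $\divv\sigma=0$. The variable $z$ is constant in the direction $(c,1)$, so
\[
\nabla w\cdot(c,1)=B=(\sigma_1,\sigma_2)\cdot(c,1).
\]
Therefore $\nabla w-(\sigma_1,\sigma_2)=\lambda\,(1,-c)$, where
\[
\lambda=\frac{x_2B'+|B'|+2}{1+c'x_2}-\sigma_1\ge\frac43-1>0 .
\]
Thus $q=\lambda(E_1-cE_2)\in L^1(\Omega)$, and $\sigma:q=H(q)$ almost everywhere. Since $\sigma$ is continuous, the flow rule follows from Lemma \ref{l:ibp}.

It remains to bound the differences from below. Fix $x_2$ and one of the intervals, of length $\ell=2^{-j}$. As a function of $x_1$, $c(z)$ is a tent of height $\ell/4$ over the same interval. It rises with slope at least $\frac13$ on at least the first quarter of the interval. So if $x_1$ lies in the first eighth, a shift by $\ell/8$ increases $c$ by at least $\ell/24$. For large $j$ we have $|P_2'|\ge\frac\beta2\ell^{\beta-1}$ on $(0,\ell/4]$, and hence $\sigma_2$ changes by at least $\beta\ell^\beta/48$. Summing over the $N_j$ intervals, we find $c_0>0$ such that for all large $j$ and $h=2^{-j-3}e_1$
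\[
\int_{(-\frac34,\frac34)^3}|\delta_h\sigma|^2\ge 2c_0\,N_j\,2^{-j(1+2\beta)}\ge c_0\,j^{-2}\,2^{-jm'}.
\]
If $\sigma\in W^{\gamma,2}_{loc}$ with $\gamma\le1$, the left-hand side is $O(2^{-2\gamma j})$. This forces $2\gamma\le m'$. \qed

\section{Concluding remarks}\label{s:rem}
The yield set enters \eqref{e:iso} only through its radius $R$. The estimate is therefore uniform along bounded families of isotropic criteria, for instance along Hosford's family as it degenerates to Tresca's criterion.

All our results are interior ones. The examples in Theorem \ref{t:sharp} are local solutions with rough boundary values. They show that \eqref{e:gen} is sharp as an interior estimate. We do not claim that $\omega(r)=O(r^2)$ is necessary for each individual $K$. Yield sets on which the deviator is unbounded, such as the uncapped Mohr--Coulomb cone, are not covered.

\section{Appendix -- Yield sets}
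\subsection{The modulus of anisotropy}
\begin{lem}\label{l:om}
Under Assumption \ref{a:K} the following statements hold.
\begin{enumerate}
\item[(i)] $\omega(\lambda r)\le(1+\lambda)^2\omega(r)$ for all $\lambda,r>0$.
\item[(ii)] Let $n\in\V$ with $|n|=1$, and let $\xi=\alpha n+[W,n]$, where $\alpha\in\R$, $W$ is skew-symmetric and $|\alpha|,|W|\le\rho$. Then
\[
H(n+\xi)+H(n-\xi)-2H(n)\le\omega(\rho)+12R\rho^2 .
\]
\item[(iii)] $\omega(r)\le4Rr$.
\item[(iv)] If $H$ is differentiable away from $0$ and $\nabla H$ is $\beta$-H\"older on the unit sphere of $\V$, where $0<\beta\le1$, then $\omega(r)=O(r^{1+\beta})$. Under \eqref{mconv} this holds with $1+\beta=m'$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $n_t=e^{tW}ne^{-tW}$. Then $n_t\in\V$, $|n_t|=1$ and $\frac d{dt}n_t=[W,n_t]$. Since $|[W,S]|\le2|W||S|$,
\begin{equation}\label{taylor}
|n_{\pm1}-n|\le2|W|,\qquad \big|n_{\pm1}-n\mp[W,n]\big|\le2|W|^2 .
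\end{equation}
The first bound and the Lipschitz continuity of $H$ give (iii).

For (i) we use the standard argument for second-order moduli. Let $|W|\le\lambda r$, $k=\lceil\lambda\rceil$ and $g(t)=H(n_t)$. Then
\[
g(1)+g(-1)-2g(0)=\sum_{|j|<k}(k-|j|)\Big(g\big(\tfrac{j+1}k\big)+g\big(\tfrac{j-1}k\big)-2g\big(\tfrac jk\big)\Big).
\]
Each bracket is at most $\omega(r)$ in absolute value, and the weights add up to $k^2\le(1+\lambda)^2$.

In (ii), the left-hand side is at most $2R|\xi|\le6R\rho$. This settles the case $\rho\ge1$. Let $\rho<1$. By \eqref{taylor},
\[
|n\pm\xi-(1\pm\alpha)\,n_{\pm1}|\le4\rho^2.
\]
As $1\pm\alpha>0$, the homogeneity of $H$ gives
\[
H(n+\xi)+H(n-\xi)\le H(n_1)+H(n_{-1})+\alpha\big(H(n_1)-H(n_{-1})\big)+8R\rho^2 .
\]
The term with $\alpha$ is at most $4R\rho^2$, and (ii) follows.

Under the hypothesis of (iv), the functions $t\mapsto H(n_t)$ with $|n|=|W|=1$ have uniformly $\beta$-H\"older derivatives. This gives $\omega(r)=O(r^{1+\beta})$. Finally, assume \eqref{mconv}. Let $\tau,\tau'\in K$ attain the maxima that define $H(n)$ and $H(n')$, where $|n|=|n'|=1$. Adding two instances of \eqref{mconv}, we get
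\[
2\kappa|\tau-\tau'|^m\le(\tau-\tau'):(n-n').
\]
So the maximizer is unique and equals $\nabla H(n)$, and it is H\"older continuous in $n$ with exponent $\frac1{m-1}=m'-1$.
\end{proof}

\subsection{Examples of admissible yield sets}\label{s:ex}
With $\V=\Sym_0$, Theorem \ref{t:iso} covers the sets of von Mises and Tresca, Hosford's sets
\[
\Big\{\sigma:\ \sum_{i<j}|\lambda_i(\sigma)-\lambda_j(\sigma)|^m\le k^m\Big\},\qquad 1\le m<\infty,
\]
and the twin-shear set $\{\sigma:\max_i|\lambda_i(\sigma^D)|\le k\}$. With $\V=\Sym$ it covers Tresca's hexagon in plane stress, the modified Cam-Clay ellipsoid of fixed size, and the Mohr--Coulomb and Drucker--Prager sets with a fixed isotropic cap. In all cases the flow rule is the associated one.

Theorem \ref{t:gen} gives $W^{1,2}_{loc}$ regularity whenever $\omega(r)=O(r^2)$. This includes all $2$-convex sets, for instance finite intersections of ellipsoids with a common interior point. Support functions add under Minkowski sums, so it also includes the sum of a $2$-convex set and an isotropic one.

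For $K_m$ with $2<m<\infty$, the function $H$ is the $\ell^{m'}$ norm. Its gradient is $(m'-1)$-H\"older on the unit sphere, so $\omega(r)=O(r^{m'})$ by Lemma \ref{l:om}(iv). For $K_\infty$ we have $\omega(r)=O(r)$ by Lemma \ref{l:om}(iii).

\end{document}
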